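\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\bm{u}}
\newcommand{\vn}{\bm{n}}
\newcommand{\bfphi}{\bm{\varphi}}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Ds}{\mathbb{D}_x}
\newcommand{\D}{\,{\rm d}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fd}{\mathfrak{d}}
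\newcommand{\tg}{\tilde g}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\newcommand{\aav}[1]{\left\langle\!\left\langle #1 \right\rangle\!\right\rangle}

\title{On thermally driven flows of a rarefied gas\\ and their incompressible limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hard sphere Boltzmann equation with gravitation in a bounded container, whose diffusely reflecting wall is unevenly heated and may move tangentially. The rescaled data are of arbitrary size. We construct global--in--time renormalized solutions that satisfy the entropy bounds of the incompressible scaling, and we prove strong convergence of their fluctuations to weak solutions of the Oberbeck--Boussinesq system with inhomogeneous Dirichlet conditions. For well prepared data, the limit is a Leray solution.
\end{abstract}

\tableofcontents

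\section{Introduction}
\label{i}

This paper deals with the passage from the Boltzmann equation to incompressible fluid dynamics for a gas kept out of equilibrium by its surroundings. The gas fills a bounded container and is subject to gravitation. The wall is unevenly heated and may slide along itself. The examples we have in mind are the Rayleigh--B\'enard and the Taylor--Couette problems. In both, the interesting dynamics starts when the forcing exceeds a threshold, so a satisfactory derivation must allow large data and arbitrary times.

Such a theory is available for a gas without boundary forcing. Bardos, Golse, and Levermore \cite{BGL} proposed to derive Leray solutions from the renormalized solutions of DiPerna and Lions \cite{DL1}. Their program was completed by Golse and Saint-Raymond \cite{GSR1,GSR2}, see also \cite{LM}. Bounded domains were treated by Masmoudi and Saint-Raymond \cite{MSR} in the Stokes regime, and by Saint-Raymond \cite{SR} and Jiang and Masmoudi \cite{JM} in the Navier--Stokes regime. In these works the wall is at rest and has constant temperature. Jiang and Zhang \cite{JZ} allow incoming data, but so close to equilibrium that the limit boundary conditions are again homogeneous.

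For non--isothermal walls, large solutions at a fixed Knudsen number were constructed by Arkeryd and Cercignani \cite{AC} and by Arkeryd and Maslova \cite{AM}. The known incompressible limits are perturbative. They concern small data \cite{EGKM,EML}, or convection close to its onset \cite{AEMN}; see also \cite{CZ,Med} for recent work on non--isothermal walls. We are not aware of any derivation of Leray solutions with inhomogeneous boundary data from the Boltzmann equation, even without gravitation. Our aim is to give one.

The obstacle is the very first estimate of the theory. If $\ep$ denotes the Mach and the Knudsen number, the relative entropy must stay of order $\ep^2$. A heated wall feeds the relative entropy, and the Darroz\`es--Guiraud inequality bounds the supply only by a quantity of order $\ep$. One may try the entropy relative to a local Maxwellian matching the wall. Its balance, however, contains the third velocity moment, which is not controlled by energy and entropy.

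Continuum mechanics of open systems meets the same difficulty, namely an unknown heat flux through the boundary. It is resolved there by the \emph{ballistic energy}: the total energy minus the entropy weighted by an extension of the boundary temperature. This method is due to Chaudhuri and Feireisl \cite{CF} and Feireisl and Novotn\'y \cite{FN}. Our starting point is the work of Chaudhuri, Feireisl, Zatorska, and Zegarli\'nski \cite{CFZZ}, who combine the ballistic energy with a second, renormalized, balance law to control the values of the density for which the ballistic energy alone is not sufficient.

We carry this scheme over to kinetic theory. The kinetic entropy flux is no better controlled than the energy flux, so the weighted part of the entropy is replaced by a \emph{bounded renormalization of its linearization}. The interior errors are then absorbed by the entropy production. At the wall the heat flux cancels, up to an error depending on the mass flux carried by the reflected particles. This quantity is controlled by a second balance law, the difference between the exact and a renormalized momentum equation.

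In the limit passage we use the square root fluctuation, the relaxation estimate, and the splitting of the collision integral of \cite{GSR2,SR}, see also \cite{ASR}. The boundary values are identified as in \cite{MSR}. Since these works do not cover our setting, we give the proofs, and we need only the $L^2$ theory of velocity averages. The convergence is strong because the wall damps acoustic waves. This effect was found by Desjardins, Grenier, Lions, and Masmoudi \cite{DGLM}, and in kinetic theory by Jiang and Masmoudi \cite{JM}. We obtain it without constructing boundary layers.

\subsection{Kinetic equation}

The state of the gas is described by the distribution function $F = F(t,x,v) \geq 0$, $x \in \Omega$, $v \in \R^3$, satisfying
\begin{equation} \label{i1}
\cT F \equiv \ep \partial_t F + v \cdot \Grad F + \ep \Grad \Phi \cdot \nabla_v F = \frac{1}{\ep} Q(F), \qquad
Q(F) = \int_{\R^3 \times S^2} B \, (F' F'_* - F F_*) \D v_* \D \sigma .
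\end{equation}
Here $\Phi = \Phi(x)$ is the gravitational potential, ${\rm d}\sigma$ is the uniform probability on the sphere, and
\[
B = |v - v_*|, \qquad v' = \frac{v + v_*}{2} + \frac{|v - v_*|}{2} \sigma, \qquad v'_* = v + v_* - v' .
\]
We write
\[
F = E M G, \qquad E = e^{\ep \Phi}, \qquad M = (2\pi)^{-3/2} e^{-|v|^2/2}.
\]
As $\cT (EM) = 0$, equation \eqref{i1} reads $\cT G = \ep^{-1} E \, \cQ(G)$, where $\cQ(G) = M^{-1} Q(MG)$. We set
\[
\av{a} = \int a M \D v, \quad \| a \|^2 = \av{|a|^2}, \quad \aav{a} = \int a B M M_* \D v \D v_* \D \sigma, \quad
\fd a = a' + a'_* - a - a_*,
\]
and $\nu(v) = 1 + |v|$, so that $B \leq \nu \nu_*$. The measure in $\aav{\cdot}$ is invariant under the exchange of the two particles and under the exchange of primed and unprimed variables. We refer to these as the collision symmetries.

The symbol $P$ denotes the orthogonal projection of $L^2(M{\rm d}v)$ onto the space of collision invariants $\cN = {\rm span}\{1, v_1, v_2, v_3, |v|^2\}$. Finally, let
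\[
\zeta = \frac{|v|^2 - 5}{2}, \qquad \mathbb{A} = v \otimes v - \frac{|v|^2}{3} \mathbb{I}, \qquad \bm{b} = \zeta v .
\]
The components of $\mathbb{A}$ and $\bm{b}$ are orthogonal to $\cN$. For $\xi = \bfphi(x) \cdot v + \psi(x) \zeta$ we have
\begin{equation} \label{i2}
\cT \xi = \mathbb{A} : \Grad \bfphi + \bm{b} \cdot \Grad \psi + \frac{|v|^2}{3} \Div \bfphi + \ep \Grad \Phi \cdot (\bfphi + \psi v).
\end{equation}

\subsection{Physical domain and the boundary conditions}

Throughout the paper, $\Omega \subset \R^3$ is a bounded domain of class $C^3$ with outer normal $\vn$, and
\begin{equation} \label{i3}
\Phi,\ \vt_B \in C^2(\overline{\Omega}), \qquad \vu_B \in C^2(\overline{\Omega}; \R^3), \qquad \Div \vu_B = 0, \qquad \vu_B \cdot \vn|_{\partial \Omega} = 0 .
\end{equation}
The wall has temperature $1 + \ep \vt_B$ and velocity $\ep \vu_B$. The interior values of $\vt_B$ and $\vu_B$ are merely extensions of the boundary data. The wall Maxwellian is $MW$, where
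\[
M W = \frac{(2\pi)^{-3/2}}{(1 + \ep \vt_B)^2} \exp \left( - \frac{|v - \ep \vu_B|^2}{2 (1 + \ep \vt_B)} \right).
\]
Thus $\av{(v \cdot \vn)_\pm W} = (2\pi)^{-1/2}$ on $\partial\Omega$, and
\begin{equation} \label{i4}
W = e^{\ep \xi_\ep + c_\ep}, \qquad \xi_\ep = \frac{\xi_B}{1 + \ep \vt_B}, \qquad \xi_B = \vu_B \cdot v + \vt_B \zeta, \qquad c_\ep = c_\ep(x) = O(\ep).
\end{equation}
We impose \emph{diffuse reflection}:
\begin{equation} \label{i5}
G = j W \quad \mbox{for } x \in \partial \Omega,\ v \cdot \vn < 0, \qquad \mbox{where } j = \sqrt{2\pi} \av{(v \cdot \vn)_+ G}.
\end{equation}
At a boundary point, the functions $M$, $W$, and $\xi_\ep$ are even with respect to the normal component of $v$. This will be used repeatedly.

\subsection{Entropy, ballistic energy}

Let $h(a|b) = a \log (a/b) - a + b$ and $h(a) = h(a|1)$. The function $h(a|b)$ is jointly convex, and
\begin{equation} \label{i6}
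(\sqrt{a} - \sqrt{b})^2 \leq h(a|b), \qquad a y \leq h(a|b) + b e^y \ \ (y \in \R), \qquad a \leq \lambda b + \frac{h(a|b)}{\log \lambda - 1} \ \ (\lambda > e).
\end{equation}
The relative entropy, the entropy production, and the Darroz\`es--Guiraud information are
\begin{gather*}
H = \av{h(G)}, \qquad \cH(t) = \int_\Omega E H, \\
D = \frac14 \aav{(G'G'_* - GG_*) \log \frac{G'G'_*}{GG_*}}, \qquad I = \av{(v \cdot \vn)_+ h(G | jW)}.
\end{gather*}
We denote $\Omega_\tau = (0,\tau) \times \Omega$, $\Gamma_\tau = (0,\tau) \times \partial \Omega$, and omit the volume and surface elements. The entropy balance reads, formally,
\begin{equation} \label{i7}
\cH(\tau) + \frac{1}{\ep^2} \int_{\Omega_\tau} E^2 D + \frac{1}{\ep} \int_{\Gamma_\tau} E \av{v \cdot \vn \, h(G)} = \cH(0).
\end{equation}

Up to conserved quantities, $\cH$ is the energy minus the entropy, that is, the ballistic energy with reference temperature $1$. To change this temperature to $1 + \ep \vt_B$ we should subtract $\ep \vt_B$ times the entropy density. If the specific entropy is normalized to vanish at $M$, the linearization of the entropy density at $M$ is $\av{\zeta (G-1)}$. Adding the contribution of the wall velocity, we are led to the \emph{renormalized ballistic energy}
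\begin{equation} \label{i8}
\mathcal{E}(t) = \int_\Omega E \av{h(G) - \ep \, \xi_\ep \, \beta_1(G)} .
\end{equation}
Here $\beta_1 \in C^2[0,\infty)$ is a fixed non--decreasing function, equal to $y - 1$ for $y \leq 2$ and constant for $y \geq 3$.

\subsection{Target system}

Let $\mathcal{L} a = - \int B \, \fd a \, M_* \D v_* \D \sigma$ be the linearized collision operator. For any polynomial $X$ orthogonal to $\cN$ there is a unique $\widehat{X} \in L^2(\nu M {\rm d} v)$, orthogonal to $\cN$, such that $\mathcal{L} \widehat{X} = X$, see \cite[Chapter 7]{CIP}. The viscosity and the heat conductivity are
\[
\mu = \frac{1}{10} \big\langle \widehat{\mathbb{A}} : \mathbb{A} \big\rangle > 0, \qquad \kappa = \frac13 \big\langle \widehat{\bm{b}} \cdot \bm{b} \big\rangle > 0 .
\]
The limit problem is the \emph{Oberbeck--Boussinesq (OB) system}
\begin{equation} \label{OB}
\begin{gathered}
\Div \vu = 0, \qquad \partial_t \vu + \Div (\vu \otimes \vu) + \Grad \Pi = \mu \Delta_x \vu - \vt \Grad \Phi, \\
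\frac52 \big( \partial_t \vt + \Div (\vt \vu) \big) - \vu \cdot \Grad \Phi = \kappa \Delta_x \vt + \frac{{\rm d} \overline{\vt}}{{\rm d} t}, \qquad \overline{\vt} = \frac{1}{|\Omega|} \int_\Omega \vt, \\
\vu|_{\partial \Omega} = \vu_B, \qquad \vt|_{\partial \Omega} = \vt_B .
\end{gathered}
\end{equation}
The non--local term accounts for the change of the mean pressure in a closed container. It was identified by Bella, Feireisl, and Oschmann \cite{BFO} in the low Mach number limit of the compressible Navier--Stokes--Fourier system.

The plan of the paper is the following. Section \ref{w} specifies the two concepts of solution, and Section \ref{M} contains the main results. Existence and the uniform bounds are shown in Section \ref{P}. The limit $\ep \to 0$ is performed in Section \ref{L}.

\section{Weak formulation}
\label{w}

The time $T > 0$ is arbitrary and fixed.

\subsection{Initial data}

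We suppose that $G_\ep(0) = G_{0,\ep} \geq 0$, where
\begin{equation} \label{w1}
\int_\Omega E \av{h(G_{0,\ep})} \leq K \ep^2
\end{equation}
with an arbitrary constant $K$. When passing to the limit, we also assume
\begin{equation} \label{w2}
\frac{G_{0,\ep} - 1}{\ep} \to g_0 \ \mbox{ weakly in } L^1(M {\rm d} v \D x), \qquad \int_\Omega \av{g_0} = 0 .
\end{equation}
The last condition normalizes the total mass.

\subsection{Boltzmann equation}

\begin{Definition}[{\bf Renormalized solution}] \label{D1}
A function $F = EMG \geq 0$ in $C_{\rm weak}([0,T]; L^1(\Omega \times \R^3))$ is a \emph{renormalized solution} of \eqref{i1}, \eqref{i5} if the following holds.
\begin{itemize}
\item The total mass $\int_\Omega E \av{G}$ is constant, $\cH \in L^\infty(0,T)$, and $D \in L^1(\Omega_T)$.
\item There is a function on $\Gamma_T \times \R^3$, called the trace and denoted again by $G$, that is integrable with the weight $|v \cdot \vn| M$ and satisfies \eqref{i5}.
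\item The identity
\begin{equation} \label{w3}
\ep \left[ \int_\Omega E \av{\beta(G) \Psi} \right]_{t=0}^{t=\tau} + \int_{\Gamma_\tau} E \av{v \cdot \vn \, \beta(G) \Psi}
= \int_{\Omega_\tau} \left( E \av{\beta(G) \cT \Psi} + \frac{E^2}{\ep} \av{\beta'(G) \cQ(G) \Psi} \right)
\end{equation}
holds for all $\tau \in [0,T]$, $\Psi \in C^1_c([0,T] \times \overline{\Omega} \times \R^3)$, and $\beta \in C^1[0,\infty)$ with $(1+y) \beta'(y)$ bounded.
\end{itemize}
\end{Definition}

This is the concept of \cite{DL1,Mi3}, written in terms of $G$.

\subsection{Oberbeck--Boussinesq system}

To a pair $(\vu, \vt)$ we associate the density fluctuation and the infinitesimal Maxwellian
\begin{equation} \label{w4}
\vr = \overline{\vt} - \vt, \qquad g = \vr + \vu \cdot v + \vt \, \frac{|v|^2 - 3}{2}.
\end{equation}
Note that $\av{v g} = \vu$, $\av{\zeta g} = \frac52 \vt - \overline{\vt}$, and $\|g\|^2 = \vr^2 + |\vu|^2 + \frac32 \vt^2$. With $\Ds \vu$ the symmetric part of $\Grad \vu$, we put
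\[
\mathcal{F}(\bfphi, \psi) = (\vu \otimes \vu - 2 \mu \Ds \vu) : \Grad \bfphi + \Big( \frac52 \vt \vu - \kappa \Grad \vt \Big) \cdot \Grad \psi + \Grad \Phi \cdot (\vr \bfphi + \psi \vu).
\]

\begin{Definition}[{\bf Weak and Leray solutions}] \label{D2}
A pair $(\vu, \vt) \in L^\infty(0,T; L^2(\Omega)) \cap L^2(0,T; H^1(\Omega))$ is a \emph{weak solution} of \eqref{OB} with the initial datum $g_0$ if $\Div \vu = 0$, the boundary conditions hold in the sense of traces, and
\begin{equation} \label{w5}
\int_\Omega \av{(\bfphi \cdot v + \psi \zeta) (g(\tau) - g_0)} = \int_{\Omega_\tau} \mathcal{F}(\bfphi, \psi) \quad \mbox{for a.a. } \tau \in (0,T)
\end{equation}
whenever $\psi \in C^\infty_c(\Omega)$, $\bfphi \in C^\infty_c(\Omega; \R^3)$, $\Div \bfphi = 0$.

It is a \emph{Leray solution} if, in addition, $g_0$ has the form \eqref{w4} with $\vu_0, \vt_0 \in L^2(\Omega)$, $\Div \vu_0 = 0$, $\vu_0 \cdot \vn|_{\partial\Omega} = 0$, and the energy inequality
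\begin{equation} \label{w6}
\left[ \int_\Omega \Big( \frac12 \|g\|^2 - \av{\xi_B g} \Big) \right]_{t=0}^{t=\tau} + \int_{\Omega_\tau} \Big( 2 \mu |\Ds \vu|^2 + \kappa |\Grad \vt|^2 \Big) \leq - \int_{\Omega_\tau} \mathcal{F}(\vu_B, \vt_B)
\end{equation}
holds for a.a. $\tau \in (0,T)$, with $g(0) = g_0$.
\end{Definition}

\section{Main results}
\label{M}

\subsection{Global--in--time existence and uniform bounds}

The first result provides solutions that stay in the incompressible regime, whatever the size of the data \eqref{i3}.

\begin{mdframed}
\begin{Theorem}[{\bf Existence, uniform bounds}] \label{T1}
Let $\Omega \subset \R^3$ be a bounded domain of class $C^3$, and let $\Phi$, $\vt_B$, $\vu_B$ satisfy \eqref{i3}. There is $\ep_0 > 0$, depending only on these data, with the following property.

For any $T > 0$, $0 < \ep \leq \ep_0$, and any initial datum satisfying \eqref{w1}, the problem \eqref{i1}, \eqref{i5} admits a renormalized solution such that
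\begin{equation} \label{M1}
\sup_{t \in [0,T]} \cH(t) + \frac{1}{\ep^2} \int_{\Omega_T} D + \frac{1}{\ep} \int_{\Gamma_T} I + \int_{\Gamma_T} (\sqrt{j} - 1)^2 \leq C \ep^2 ,
\end{equation}
and, for any $\tau \in [0,T]$,
\begin{equation} \label{M2}
\cH(\tau) + \frac{1}{\ep^2} \int_{\Omega_\tau} E^2 D + \frac{1}{\ep} \int_{\Gamma_\tau} E \av{v \cdot \vn \, h(G)} \leq \cH(0) + C \ep^3 .
\end{equation}
The constant $C = C(T, K, \Omega, \Phi, \vt_B, \vu_B)$ is independent of $\ep$.
\end{Theorem}
\end{mdframed}

The proof is given in Section \ref{P}.

\subsection{Incompressible limit}

\begin{mdframed}
\begin{Theorem}[{\bf Incompressible limit}] \label{T2}
Under the hypotheses of Theorem \ref{T1}, let $F_\ep = EMG_\ep$, $\ep \to 0$, be any sequence of renormalized solutions satisfying \eqref{M1} and \eqref{w2}. Then, for a subsequence,
\[
\frac{G_\ep - 1}{\ep} \to g \quad \mbox{strongly in } L^1 \big( \Omega_T \times \R^3; (1 + |v|^2) M \D v \D x \D t \big),
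\]
where $g$ is given by \eqref{w4} and $(\vu, \vt)$ is a weak solution of the OB system \eqref{OB} with the initial datum $g_0$.

Suppose, in addition, that \eqref{M2} holds and that the data are well prepared: $g_0$ has the form required in Definition \ref{D2}, and $\ep^{-2} \cH_\ep(0) \to \frac12 \int_\Omega \|g_0\|^2$. Then $(\vu, \vt)$ is a Leray solution.
\end{Theorem}
\end{mdframed}

The proof is given in Section \ref{L}.

\begin{Remark}
There is no restriction on the Rayleigh or the Reynolds number, and every initial state of a Leray solution is attained. Indeed $G_{0,\ep} = (1 + \ep g_0)_+$ satisfies $h(G_{0,\ep}) \leq \ep^2 g_0^2$, and is well prepared by the dominated convergence theorem.
\end{Remark}

\begin{Remark}
Like the entropy inequality in the DiPerna--Lions theory, the relations \eqref{M1}, \eqref{M2} are inherited from an approximation scheme. We do not claim that they follow from Definition \ref{D1} alone. The constant $C$ obtained below grows exponentially with $T$.
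\end{Remark}

\section{Proof of Theorem \ref{T1}}
\label{P}

We use the standard theory of the linear inflow problem for $\cT$, see \cite{BP,Mi1}. Given a source, an initial datum, and an incoming trace in $L^p$, $1 \leq p \leq \infty$, there is a unique solution, obtained by integration along characteristics. Its outgoing trace is in $L^p$, and the chain rule and Green's formula hold. Boundary norms are always taken with the weight $|v \cdot \vn|$.

In this section, $a \lesssim b$ stands for $a \leq Cb$ with $C$ independent of $\ep$, $T$, $K$, and the approximation index $n$. We take $\ep$ small, in particular $\frac12 \leq E \leq 2$.

\subsection{Approximate problems}

For $n \geq \ep^{-4}$, let $Q_n = Q^+_n - Q^-_n$ be the collision operator with the kernel
\[
B_n = \frac{\min \{ |v - v_*|, n \}}{1 + \frac1n \int F \D v},
\]
cf. \cite{DL1}. We solve $\cT F = \ep^{-1} Q_n(F)$ with $G(0) = \min\{ G_{0,\ep}, n \} + \frac1n$ and
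\begin{equation} \label{P1}
G = j W \ \mbox{ for } v \cdot \vn < 0, \qquad j = \min \Big\{ \Big( 1 - \frac1n \Big) j^+ + \frac1n, \ n \Big\}, \qquad j^+ = \sqrt{2\pi} \av{(v \cdot \vn)_+ G}.
\end{equation}

On non--negative functions of $v$, the map $Q_n$ is Lipschitz in $L^1$, and
\[
Q^-_n(F) \leq n^2 F, \qquad \| \nu^m Q^+_n(F) \|_{L^1} \leq C_{n,m} \| \nu^m F \|_{L^1}, \qquad \| Q^+_n(F) \|_{L^\infty} \leq C_n \| F \|_{L^\infty}.
\]
The second bound follows from $\nu' \leq \nu + \nu_*$. For the third one, fix $v$ and $\sigma$. The map $v_* \mapsto v'$ is injective with Jacobian at least $\frac18$ on $\{ (v - v_*) \cdot \sigma \leq 0 \}$, and so is $v_* \mapsto v'_*$ on the complement.

Starting from $F^0 = 0$, we solve
\[
\ep \cT F^{l+1} + n^2 F^{l+1} = Q_n(F^l) + n^2 F^l \geq 0,
\]
with $j$ in \eqref{P1} computed from $F^l$. Let $\| \cdot \|_\lambda$ denote the $L^1$ norm with the weight $e^{-\lambda t}$. The differences $d^l = F^{l+1} - F^l$ and their outgoing traces $d^l_+$ satisfy
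\[
\ep \lambda \| d^{l+1} \|_\lambda + \| d^{l+1}_+ \|_\lambda \leq C_{n,\ep} \| d^l \|_\lambda + \Big( 1 - \frac1n \Big) \| d^l_+ \|_\lambda .
\]
Taking $\lambda$ large, we see that the iterates converge to a solution $F_n$.

The incoming data lie between $\frac1n EMW$ and $n EMW$, and $\frac12 |v|^2 - \ep \Phi$ is constant along characteristics. Together with the above bounds on $Q_n^\pm$, this shows that $C_{n,\ep,T}^{-1} e^{-|v|^2} \leq F_n \leq C_{n,\ep,T}$, and that $F_n$ and its trace have finite moments of all orders. In particular, $|\log G_n| \leq C_{n,\ep,T} \nu^2$. Consequently, $F_n$ satisfies \eqref{w3}, the entropy balance \eqref{i7}, and the local momentum balance.

Until Section \ref{concl} we drop the index $n$. The symbols $\aav{\cdot}$, $\cQ$, and $D$ refer to the kernel $B_n$, and $j$ is given by \eqref{P1}.

\subsection{Uniform bounds}

\subsubsection{Structural bounds}

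The next two lemmas concern a function $G = G(v) \geq 0$ with finite $H$ and $D$. They hold for the kernels $B_n$ as well as for $B$. We introduce
\[
z = \sqrt{G} - 1, \qquad [z] = \min \{ |z|, 1 \}, \qquad r = \sqrt{G'G'_*} - \sqrt{GG_*},
\]
and record that
\begin{equation} \label{P2}
\aav{r^2} \leq D, \qquad r = \fd z + z' z'_* - z z_*, \qquad G'G'_* - GG_* = r^2 + 2 r \sqrt{GG_*}.
\end{equation}

\begin{Lemma} \label{LP1}
We have $\|z\|^2 \leq H$ and, for any $\eta > 0$,
\begin{align}
\| z - Pz \| + \| z [z] \| &\lesssim \min \big\{ \|z\|, \ \|z\|^2 + \sqrt{D} \big\}, \label{P3} \\
\big\langle e^{|v|^2/8} [z]^2 \big\rangle + \av{\nu^2 z^2} &\lesssim H + \sqrt{D}, \label{P4} \\
\av{\nu z^2} \lesssim \sqrt{H} + H, \qquad \av{\nu G} &\leq \eta H + C(\eta). \label{P5}
\end{align}
\end{Lemma}

\begin{proof}
The first claim follows from \eqref{i6}. We use the spectral gap estimate of \cite{BM}:
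\[
\| a - Pa \|^2 \lesssim \int \min \{ |v - v_*|, 1 \} \, |\fd a|^2 M M_* \D v \D v_* \D \sigma \quad \mbox{for all } a \in L^2(M {\rm d} v).
\]
If $\|z\| \leq 1$, then $\int F \D v \leq 8$ and $B_n \geq \frac19 \min \{ |v - v_*|, 1 \}$. Hence \eqref{P2} yields $\| z - Pz \| \lesssim \sqrt{D} + \|z\|^2$. For $\|z\| > 1$ this inequality is trivial. Distinguishing the cases $|z - Pz| \geq |Pz|$ and $|z - Pz| < |Pz|$ we get
\[
[z]^2 \leq |z| [z] \leq 2 |z - Pz| + 4 (Pz)^2, \qquad \mbox{where } |Pz| \lesssim \nu^2 \|z\| .
\]
This proves \eqref{P3} and, as $\langle e^{|v|^2/4} \rangle < \infty$, the bound on the first term in \eqref{P4}. On the set $\{ z > 1 \}$, inequality \eqref{i6} with $y = \nu^2/16$ gives $\nu^2 z^2 \leq \nu^2 G \lesssim h(G) + e^{|v|^2/8} [z]^2$. Elsewhere $|z| = [z]$, and \eqref{P4} follows.

The same choice of $y$ shows $\av{\nu^2 z^2} \lesssim 1 + H$, whence $\av{\nu z^2} \leq \|z\| \|\nu z\| \lesssim \sqrt{H} + H$. The last claim is \eqref{i6} with $y = \nu / \eta$.
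\end{proof}

We need two renormalizations: $\beta_1$ from \eqref{i8}, and
\[
\beta_2(y) = \frac{2(y-1)}{y+1}.
\]
Both satisfy $\beta(1) = 0$, $\beta'(1) = 1$, and $|\beta'| + |\beta''| \lesssim (1+y)^{-2}$. By Taylor's formula,
\begin{equation} \label{P6}
|\beta(G)| + |k| \lesssim [z], \qquad |\beta(G) - 2z| \lesssim |z| [z], \qquad \mbox{where } k = \sqrt{G} \beta'(G) - 1 .
\end{equation}
Let $\chi_\ep(v) = \chi(\ep^{1/4} v)$, where $\chi \in C^\infty_c(\R^3; [0,1])$ equals $1$ on the unit ball. For $\xi \in \cN$, the \emph{conservation defect} is
\[
\cD_\beta(\xi) = \av{\chi_\ep \, \xi \, \beta'(G) \cQ(G)}.
\]

\begin{Lemma} \label{LP2}
Let $\beta \in \{ \beta_1, \beta_2 \}$, $\xi \in \cN$, and let $X$ be a polynomial orthogonal to $\cN$. Then
\begin{equation} \label{P7}
\cD_\beta(\xi) = \aav{\chi_\ep \xi \beta'(G) r^2} + 2 \aav{r \xi \chi_\ep (k + z_* + k z_*)} - 2 \aav{r \xi (1 - \chi_\ep)},
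\end{equation}
and, for any $\eta > 0$,
\begin{equation} \label{P8}
\sqrt{D} + \left| \av{X \beta(G)} \right| + \frac{1}{\ep} \left| \cD_\beta(\xi) \right| \lesssim (\eta + \sqrt{\ep}) \frac{D}{\ep^2} + C(\eta) (H + \ep^2).
\end{equation}
The constants depend on $X$ and $\|\xi\|$.
\end{Lemma}

\begin{proof}
By the collision symmetries, $\aav{r \xi} = - \frac14 \aav{r \, \fd \xi} = 0$. Since $\beta'(G) \sqrt{GG_*} = (1+k)(1+z_*)$, identity \eqref{P7} follows from \eqref{P2}.

Now $|\chi_\ep \xi| \lesssim \ep^{-1/2}$, the function $k$ is bounded, and the kernel does not exceed $\nu \nu_*$. The Cauchy--Schwarz inequality, \eqref{P4}, and \eqref{P6} give
\[
|\cD_\beta(\xi)| \lesssim \ep^{-1/2} D + \sqrt{D} \big( H + \sqrt{D} + \ep^4 \big)^{1/2}.
\]
Next, $\av{X \beta(G)} = 2 \av{X (z - Pz)} + \av{X (\beta(G) - 2z)}$, so that $|\av{X\beta(G)}| \lesssim H + \sqrt{D}$ by \eqref{P3}. We conclude by Young's inequality, using $\sqrt{D} \leq \eta' \ep^{-2} D + \ep^2 / \eta'$ with $\eta'$ sufficiently small.
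\end{proof}

Let $\xi \in C^1(\overline{\Omega}; \cN)$ and take $\Psi = \chi_\ep \xi$ in \eqref{w3}. As $\beta_1$ and $\beta_2$ are bounded, the cut--off can be removed from all terms but the last, with an exponentially small error. Thus
\begin{equation} \label{P9}
\begin{split}
\ep \left[ \int_\Omega E \av{\xi \beta(G)} \right]_{t=0}^{t=\tau} &+ \int_{\Gamma_\tau} E \av{v \cdot \vn \, \xi \beta(G)} \\
&= \int_{\Omega_\tau} \left( E \av{\beta(G) \cT \xi} + \frac{E^2}{\ep} \cD_\beta(\xi) \right) + O \big( \ep^4 (1 + \tau) \big).
\end{split}
\end{equation}

\subsubsection{Flux of the ballistic energy through the wall}

The following lemma expresses the cancellation of the boundary heat flux.

\begin{Lemma} \label{LP3}
Let $x \in \partial \Omega$, $j > 0$, and let $G \geq 0$ satisfy $G = jW$ for $v \cdot \vn < 0$, with $I < \infty$. If $\ep$ is small enough, independently of $x$, $j$, and $G$, then
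\begin{equation} \label{P10}
\av{v \cdot \vn \, \big( h(G) - \ep \xi_\ep \beta_1(G) \big)} \geq \frac12 I + (\log j + c_\ep) \av{v \cdot \vn \, G} - C \ep^2 \big( (\sqrt{j} - 1)^2 + \ep^2 \big).
\end{equation}
\end{Lemma}

\begin{proof}
Put $Z = jW$ and $R(y) = y - 1 - \beta_1(y)$. All integrals below converge by \eqref{i6}. Any function of $Z$ and $\xi_\ep$ is even in $v \cdot \vn$, so it has zero flux. Since
\[
h(G) - h(Z) = h(G|Z) + (G - Z)(\log j + c_\ep + \ep \xi_\ep),
\]
we obtain
\begin{equation} \label{P11}
\av{v \cdot \vn \, h(G)} = I + (\log j + c_\ep) \av{v \cdot \vn \, G} + \ep \av{(v \cdot \vn)_+ \xi_\ep (G - Z)} .
\end{equation}
Similarly, $\av{v \cdot \vn \, \xi_\ep \beta_1(G)} = \av{(v \cdot \vn)_+ \xi_\ep (\beta_1(G) - \beta_1(Z))}$. It remains to estimate
\[
\ep \av{(v \cdot \vn)_+ \xi_\ep \big( R(G) - R(Z) \big)} .
\]

The derivative of $y \mapsto R(y^2)$ is bounded by a multiple of $|y - 1|$ for $y \geq 0$. With $d = |\sqrt{G} - \sqrt{Z}|$, we therefore have
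\[
\ep |\xi_\ep| \, |R(G) - R(Z)| \leq C \ep \nu^2 d \, |\sqrt{Z} - 1| + C \ep \nu^2 d^2, \qquad d^2 \leq h(G|Z).
\]
As $\sqrt{Z} - 1 = (\sqrt{j} - 1) \sqrt{W} + \sqrt{W} - 1$, the first term contributes at most
\[
C \ep \sqrt{I} \big( |\sqrt{j} - 1| + \ep \big) \leq \frac14 I + C \ep^2 \big( (\sqrt{j} - 1)^2 + \ep^2 \big).
\]
The second term is less than $\frac14 h(G|Z)$ where $\nu^2 \leq \ep^{-1/2}$. Elsewhere we use $d^2 \leq G + Z$ and \eqref{i6} to get
\[
C \ep \nu^2 d^2 \leq \frac14 h(G|Z) + Z e^{4 C \ep \nu^2}.
\]
The flux of the last summand over $\{ \nu^2 > \ep^{-1/2} \}$ is $O(\ep^4 j)$, and $j \leq 2 + 2 (\sqrt{j} - 1)^2$.
\end{proof}

Under \eqref{P1}, we have $\sqrt{2\pi} \av{v \cdot \vn \, G} = j^+ - j$. This number equals $(j-1)/(n-1)$ if $j < n$ and is positive if $j = n$, so it has the sign of $\log j$. Considering separately $|\log j| \geq 2 |c_\ep|$ and $|\log j| < 2 |c_\ep|$, we find
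\begin{equation} \label{P12}
(\log j + c_\ep) \av{v \cdot \vn \, G} \geq \frac16 |\log j| \, |j^+ - j| - \frac{C}{n}.
\end{equation}

\subsubsection{Controlling large values of $j$}

The last term in \eqref{P10} grows linearly in $j$, and a bounded renormalization cannot control it. We extend $\vn$ to a field in $C^1(\overline{\Omega}; \R^3)$ and use the multiplier $\xi = v \cdot \vn$, which is classical in trace estimates, cf. \cite{AM,Mi3}.

The exact momentum balance is \eqref{P9} with $\beta(y) = y - 1$, with no defect and no error. We subtract from it \eqref{P9} with $\beta = \beta_2$. The linear parts cancel, since
\[
z^2 \leq G - 1 - \beta_2(G) = \frac{(G-1)^2}{G+1} \leq 2 z^2 .
\]
Hence
\[
\int_{\Gamma_\tau} \av{(v \cdot \vn)^2 z^2} \lesssim \ep \sum_{t \in \{0, \tau\}} \int_\Omega \av{\nu z^2}(t) + \int_{\Omega_\tau} \Big( \av{\nu^2 z^2} + \frac1\ep |\cD_{\beta_2}(v \cdot \vn)| \Big) + \ep^4 (1 + \tau).
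\]
For incoming velocities, $z = \sqrt{jW} - 1$. Integrating over those with $|v| \leq 1$ we get $(\sqrt{j} - 1)^2 \lesssim \av{(v \cdot \vn)^2 z^2} + \ep^2$. By virtue of \eqref{P4}, \eqref{P5}, and \eqref{P8}, we conclude
\begin{equation} \label{P13}
\int_{\Gamma_\tau} (\sqrt{j} - 1)^2 \lesssim \cH(0) + \cH(\tau) + \int_0^\tau \cH \D t + \frac{1}{\ep^2} \int_{\Omega_\tau} D + \ep^2 (1 + \tau).
\end{equation}

\subsubsection{Ballistic energy inequality}

Subtracting \eqref{P9}, with $\beta = \beta_1$ and $\xi = \xi_\ep$, from the entropy balance \eqref{i7}, we obtain
\begin{equation} \label{P14}
\begin{split}
\big[ \mathcal{E} \big]_{t=0}^{t=\tau} + \frac{1}{\ep^2} \int_{\Omega_\tau} E^2 D &+ \frac1\ep \int_{\Gamma_\tau} E \av{v \cdot \vn \, \big( h(G) - \ep \xi_\ep \beta_1(G) \big)} \\
&\leq - \int_{\Omega_\tau} \left( E \av{\beta_1(G) \cT \xi_\ep} + \frac{E^2}{\ep} \cD_{\beta_1}(\xi_\ep) \right) + C \ep^3 (1 + \tau).
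\end{split}
\end{equation}
By \eqref{P6}, $|\mathcal{E} - \cH| \lesssim \ep \sqrt{\cH}$. We compute $\cT \xi_\ep$ from \eqref{i2}, where
\begin{equation} \label{P15}
\bfphi = \frac{\vu_B}{1 + \ep \vt_B}, \qquad \psi = \frac{\vt_B}{1 + \ep \vt_B}, \qquad \Div \bfphi = - \ep \, \frac{\vu_B \cdot \Grad \vt_B}{(1 + \ep \vt_B)^2}.
\end{equation}
The terms with $\mathbb{A}$ and $\bm{b}$, as well as the defect, are covered by \eqref{P8}. The other two terms in \eqref{i2} carry the factor $\ep$ and contribute $O(\ep \sqrt{H})$. We fix $\eta$ small in \eqref{P8} and apply \eqref{P10}, \eqref{P12} to the boundary integral. For small $\ep$ this yields
\begin{align*}
\cH(\tau) + \frac{1}{\ep^2} \int_{\Omega_\tau} D &+ \frac1\ep \int_{\Gamma_\tau} \big( I + |\log j| \, |j^+ - j| \big) \\
&\lesssim \cH(0) + \ep^2 (1 + \tau) + \int_0^\tau \cH \D t + \ep \int_{\Gamma_\tau} (\sqrt{j} - 1)^2 .
\end{align*}
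Thanks to the factor $\ep$ and \eqref{P13}, the last integral can be absorbed if $\ep \leq \ep_0$, where $\ep_0$ is independent of $T$, $K$, and $n$. Gronwall's lemma and one more use of \eqref{P13} give
\begin{equation} \label{P16}
\sup_{[0,T]} \cH + \frac{1}{\ep^2} \int_{\Omega_T} D + \frac1\ep \int_{\Gamma_T} \big( I + |\log j| \, |j^+ - j| \big) + \int_{\Gamma_T} (\sqrt{j} - 1)^2 \lesssim e^{CT} \big( \cH(0) + \ep^2 \big).
\end{equation}

\subsection{Conclusion}
\label{concl}

We let $n \to \infty$ with $\ep$ fixed. By dominated convergence, $F_n(0) \to F(0)$ in $L^1$ and $\cH_n(0) \to \cH(0)$. By \eqref{P16}, $j_n$ is bounded in $L^1(\Gamma_T)$, and
\begin{equation} \label{P17}
\int_{\Gamma_T} |j^+_n - j_n| \leq \frac{1}{n-1} \int_{\Gamma_T} |j_n - 1| + \frac{C}{\log n} \to 0 .
\end{equation}

We invoke the weak stability theorem of DiPerna and Lions \cite{DL1,DL2}, see \cite{Li,Mi2} for force fields and bounded domains, together with Mischler's theorem on the convergence of traces \cite{Mi3}. These statements do not involve the boundary condition.

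\begin{Proposition} \label{PP1}
Let $F_n \geq 0$ solve $\cT F_n = \ep^{-1} Q_n(F_n)$ in $\Omega_T \times \R^3$, with $F_n(0)$ convergent in $L^1$. Suppose that $\sup_t \cH_n$, $\int_{\Omega_T} D_n$, and the $L^1$ norms of the traces are bounded. Then, for a subsequence, $F_n \to F$ in $C_{\rm weak}([0,T]; L^1)$. The limit has a trace and satisfies \eqref{w3} with the kernel $B$. The quantities $\cH(\tau)$ and $\int_{\Omega_\tau} E^2 D$ do not exceed the lower limits of their approximations. On any measurable subset of $\Gamma_T \times \R^3$ where the traces of $F_n$ converge weakly in $L^1$, their limit is the trace of $F$.
\end{Proposition}

The hypotheses hold by \eqref{P16}, \eqref{P17}, and \eqref{P17} shows that the limit conserves mass. We recover the boundary condition as in \cite{Mi3}. By the biting lemma, there are a subsequence, a function $j \in L^1(\Gamma_T)$, and increasing sets $A_m \subset \Gamma_T$ such that $|\Gamma_T \setminus A_m| \to 0$ and $j_n \to j$ weakly in $L^1(A_m)$ for each $m$. The last inequality in \eqref{i6}, with $b = j_n W$, and the bound on $I_n$ show that the traces are uniformly integrable on $A_m \times \R^3$. Hence they converge weakly there to the trace of $F$. In view of \eqref{P17}, we get \eqref{i5}. The bound \eqref{M1} follows from \eqref{P16} by convexity, first on $A_m$ and then letting $m \to \infty$.

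To see \eqref{M2}, we rewrite \eqref{P11} as
\[
\av{v \cdot \vn \, h(G_n)} = \av{(v \cdot \vn)_+ h(G_n | j_n e^{c_\ep})} + (\log j_n + c_\ep) \av{v \cdot \vn \, G_n} - \gamma_\ep j_n ,
\]
where $\gamma_\ep(x) = \av{(v \cdot \vn)_+ W (e^{-\ep \xi_\ep} - 1 + \ep \xi_\ep)}$ satisfies $0 \leq \gamma_\ep \lesssim \ep^2$. The first term is non--negative and convex in $(G_n, j_n)$. The second one is at least $-C/n$ and is absent for the limit solution. For the third one, we use weak convergence on $A_m$ and $j_n \leq 2 + 2(\sqrt{j_n} - 1)^2$ on the complement, obtaining
\[
\limsup_{n \to \infty} \int_{\Gamma_\tau} E \gamma_\ep j_n \leq \int_{\Gamma_\tau} E \gamma_\ep j + C \ep^4 .
\]
Thus \eqref{i7} turns into \eqref{M2}, and Theorem \ref{T1} is proved. $\Box$

\section{Incompressible limit -- proof of Theorem \ref{T2}}
\label{L}

From now on $\beta = \beta_1$, the constants may depend on $T$ and on the bound \eqref{M1}, and subsequences are not relabeled. We write $L^p(w)$ for the Lebesgue space on $\Omega_T \times \R^3$ with the measure $w(v) M \D v \D x \D t$.

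\subsection{Weak limits, boundary values}

Set
\[
g_\ep = \frac{\beta(G_\ep)}{\ep}, \qquad \tg_\ep = \frac{2 z_\ep}{\ep}, \qquad q_\ep = \frac{2 r_\ep}{\ep^2},
\]
and note that $|\beta(G)|$ is comparable to $[z]$. By \eqref{M1} and Lemma \ref{LP1}, $g_\ep(t)$ and $\tg_\ep(t)$ are bounded in $L^2(M {\rm d} v \D x)$ uniformly in $t$, and
\begin{equation} \label{L1}
g_\ep \mbox{ is bounded in } L^2(e^{|v|^2/8}), \qquad \tg_\ep \mbox{ is bounded in } L^2(\nu^2).
\end{equation}
We may assume that $g_\ep \to g$ weakly-$*$ in $L^\infty(0,T; L^2(M {\rm d} v \D x))$, and that $q_\ep \to q$ weakly in the Hilbert space with the square norm $\int_{\Omega_T} \aav{q^2}$. Since $|G - 1 - \beta(G)| \lesssim z^2$, hypothesis \eqref{w2} and the conservation of mass yield
\begin{equation} \label{L2}
g_\ep(0) \to g_0 \mbox{ weakly in } L^2(M {\rm d} v \D x), \qquad \int_\Omega \av{g_\ep(t)} \to 0 \mbox{ uniformly in } t.
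\end{equation}

By \eqref{w3} and \eqref{P2},
\begin{equation} \label{L3}
\cT g_\ep = S_\ep \equiv \frac{E}{\ep^2} \int B \Big( \beta'(G_\ep) r_\ep^2 + 2 (1 + k_\ep) r_\ep \sqrt{G_{\ep *}} \Big) M_* \D v_* \D \sigma .
\end{equation}
It follows from \eqref{M1}, \eqref{P4}, and \eqref{P6} that
\begin{equation} \label{L4}
S_\ep = \int B q_\ep M_* \D v_* \D \sigma + O(\ep) \quad \mbox{in } L^1(1).
\end{equation}
The integral in \eqref{L4} is bounded in $L^2(\nu^{-1})$ and is orthogonal to $\cN$.

On the boundary, we decompose
\[
z_\ep = \big( \sqrt{G_\ep} - \sqrt{j_\ep W} \big) + \big( \sqrt{j_\ep} - 1 \big) + \sqrt{j_\ep} \big( \sqrt{W} - 1 \big).
\]
By \eqref{M1} and \eqref{i4}, $\tg_\ep = d_\ep + \xi_B + O(\sqrt{\ep})$ in $L^2(\Gamma_T \times \R^3; |v \cdot \vn| M)$. Here $d_\ep = \ep^{-1} (2 \sqrt{j_\ep} - 2 + c_\ep)$ is independent of $v$ and bounded in $L^2(\Gamma_T)$. As $|g_\ep - \tg_\ep| \lesssim \min \{ |\tg_\ep|, \ep \tg_\ep^2 \}$, the trace of $g_\ep$ is bounded in the same space, and
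\begin{equation} \label{L5}
g_\ep - d_\ep - \xi_B \to 0 \quad \mbox{in } L^{3/2}(\Gamma_T \times \R^3; |v \cdot \vn| M).
\end{equation}

The boundary values of the limits will be identified by the following observation.

\begin{Lemma} \label{LL1}
Let $f \in L^2(\Omega; \cN)$, $f_B \in L^2(\partial \Omega; \cN)$, and $S \in L^2(\Omega \times \R^3; \nu^{-1} M)$ satisfy
\[
\int_{\partial \Omega} \av{v \cdot \vn \, f_B \Psi} = \int_\Omega \av{f \, v \cdot \Grad \Psi + S \Psi} \quad \mbox{for all } \Psi \in C^1_c(\overline{\Omega} \times \R^3).
\]
Then $f \in H^1(\Omega; \cN)$, its norm is controlled by those of $f$ and $S$ in the above spaces, and $f|_{\partial \Omega} = f_B$.
\end{Lemma}

\begin{proof}
Write $f = f_0 + \bm{f}_1 \cdot v + f_2 |v|^2$. Then $S = v \cdot \Grad f$ is a cubic polynomial in $v$, so its coefficients $\Grad f_0$, $\Ds \bm{f}_1$, $\Grad f_2$ belong to $L^2(\Omega)$. Korn's inequality gives $f \in H^1$, and integration by parts identifies the trace.
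\end{proof}

\subsection{Compactness in the space variable}

We use the $L^2$ averaging lemma of DiPerna, Lions, and Meyer \cite{DLM} in the following form. If $f, f^* \in L^2(\R \times \R^3 \times \R^3)$ and
\[
(\partial_t + v \cdot \Grad) f = (1 - \Delta_{t,x})^{3/8} (1 - \Delta_v)^{1/2} f^*,
\]
then, for any $\alpha \in C^\infty_c(\R^3)$, the norm of $\int f \alpha \D v$ in $H^{1/16}(\R^4)$ is at most $C(\alpha) (\|f\|_{L^2} + \|f^*\|_{L^2})$.

\begin{Lemma} \label{LL2}
Let $a_\ep = \av{|g_\ep|}$, or $a_\ep = \av{\xi g_\ep}$ with $\xi \in \cN$. For any $\eta > 0$ there is a sequence $\tilde a_\ep$, bounded in $L^2(0,T; H^{1/16}(\Omega))$, such that $\limsup_{\ep \to 0} \| a_\ep - \tilde a_\ep \|_{L^2(\Omega_T)} \leq \eta$.
\end{Lemma}

\begin{proof}
As $g_\ep$ is bounded in $L^2(1)$, it is enough to treat $a_\ep = \int f \D v$, where $f = \alpha g_\ep$ or $f = \alpha |g_\ep|$ with a fixed $\alpha \in C^\infty_c(\R^3)$.

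Let $\delta > 0$. By \eqref{P5}, there is $\Lambda$ such that $\av{\nu G_\ep} \leq \delta^2 H_\ep$ if $H_\ep > \Lambda$, while $\av{\nu G_\ep} \leq C(\delta)$ otherwise. We split $S_\ep = S^1 + S^2$, where $S^1$ is the part of \eqref{L3} linear in $r_\ep$, restricted to $\{ H_\ep \leq \Lambda \}$. By the Cauchy--Schwarz inequality and \eqref{M1},
\[
\| S^1 \|_{L^2(\nu^{-1})} \leq C(\delta), \qquad \| S^2 \|_{L^1(1)} \lesssim \frac{1}{\ep^2} \int_{\Omega_T} \big( D_\ep + \delta \sqrt{D_\ep H_\ep} \big) \lesssim \ep (\ep + \delta).
\]
Since $\cT |g_\ep| = {\rm sgn}(g_\ep) S_\ep$, in both cases $f + \cT f$ is the sum of a function bounded by $C(\delta)$ in $L^2$ and a function of size $\ep (\ep + \delta)$ in $L^1$. Let $f^2$ solve the inflow problem for $1 + \cT$ with the latter source and zero data, and put $f^1 = f - f^2$. The initial datum and the incoming trace of $f^1$ are those of $f$, which are bounded in $L^2$. Therefore
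\[
\| f^2 \|_{L^1} \lesssim \ep (\ep + \delta), \qquad
\ep \sup_t \| f^1(t) \|^2_{L^2} + \| f^1 \|^2_{L^2} + \| \cT f^1 \|^2_{L^2} + \| f^1 \|^2_{L^2(\Gamma_T \times \R^3; |v \cdot \vn|)} \leq C(\delta).
\]

Take $\tilde \alpha \in C^\infty_c(\R^3)$ equal to $1$ on the support of $\alpha$, and extend $\sqrt{\ep} \, \tilde\alpha(v) f^1(\ep t, x, v)$ by zero to all $(t,x) \in \R^4$. This function is bounded in $L^2$. Its image under $\partial_t + v \cdot \Grad$ is the sum of an $L^2$ function, the $v$--divergence of an $L^2$ field, and a measure on the boundary of $(0, T/\ep) \times \Omega$ with $L^2$ density, all bounded by $C(\delta)$. By the trace theorem, the measure is bounded in $L^2_v(H^{-3/4}_{t,x})$. The averaging lemma applies. Returning to the original time, we see that $a^1 = \int f^1 \tilde \alpha^2 \D v$ is bounded by $C(\delta)$ in $L^2(0,T; H^{1/16}(\Omega))$.

Finally, $|a_\ep| \leq C_1 / \ep$ because $\beta$ is bounded. Let $\tilde a_\ep$ be the truncation of $a^1$ at the levels $\pm C_1/\ep$, which does not increase the Sobolev--Slobodeckii norm. Then $|a_\ep - \tilde a_\ep| \leq \min \{ |a_\ep - a^1|, 2 C_1/\ep \}$, whence
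\[
\| a_\ep - \tilde a_\ep \|^2_{L^2(\Omega_T)} \lesssim \frac1\ep \| f^2 \|_{L^1} \lesssim \ep + \delta
\]
with a constant independent of $\delta$.
\end{proof}

\begin{Lemma} \label{LL3}
We have $g_\ep - \tg_\ep \to 0$ and $g_\ep - P g_\ep \to 0$ in $L^2(1)$.
\end{Lemma}

\begin{proof}
By \eqref{P3}, \eqref{P6}, and \eqref{M1}, it suffices to show
\begin{equation} \label{L6}
\frac{1}{\ep^2} \int_{\Omega_T} \min \big\{ \|z_\ep\|^2, \|z_\ep\|^4 \big\} \to 0 .
\end{equation}
Let $\eta > 0$. By \eqref{P5}, there is $\Lambda$ such that $\|z_\ep\|^2 \leq 1 + \av{G_\ep} \leq \eta H_\ep$ if $H_\ep > \Lambda$. Hence the integrand in \eqref{L6} is at most $\eta H_\ep$ outside the set
\[
\mathcal{O}_\ep = \big\{ (t,x) \in \Omega_T \ \big| \ H_\ep \leq \Lambda, \ \|z_\ep\|^2 > \eta \big\},
\]
and at most $\Lambda$ on it. We have to prove that $|\mathcal{O}_\ep| = o(\ep^2)$.

By \eqref{i6}, $\|z\|^2 \leq \lambda \av{[z]} + H / (\log \lambda - 1)$ for $\lambda > e$; indeed $z^2 \leq \lambda [z]$ if $G \leq \lambda$, while $z^2 \leq G \leq h(G)/(\log\lambda - 1)$ otherwise. Choosing $\lambda$ large we find $c = c(\eta, \Lambda) > 0$ such that $a_\ep = \av{|g_\ep|} \geq c/\ep$ on $\mathcal{O}_\ep$. Thus
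\[
\frac{|\mathcal{O}_\ep|}{\ep^2} \leq \frac{1}{c^2} \int_{\mathcal{O}_\ep} a_\ep^2 .
\]
Every time slice of $\mathcal{O}_\ep$ has measure $O(\ep^2/\eta)$, and $H^{1/16}(\Omega) \subset L^p(\Omega)$ for some $p > 2$. By Lemma \ref{LL2} and H\"older's inequality, the right--hand side tends to zero.
\end{proof}

In particular, $g = \vr + \vu \cdot v + \vt (|v|^2 - 3)/2$ for some $\vr, \vu, \vt \in L^\infty(0,T; L^2(\Omega))$. We divide \eqref{w3} by $\ep$ and pass to the limit by means of \eqref{L4}, \eqref{L5}. For a.a. $t$, we arrive at the hypothesis of Lemma \ref{LL1}, with $f = g(t)$ and with $f_B - \xi_B$ independent of $v$. Consequently,
\begin{equation} \label{L7}
\vr, \vu, \vt \in L^2(0,T; H^1(\Omega)), \qquad (\vu, \vt)|_{\partial \Omega} = (\vu_B, \vt_B), \qquad v \cdot \Grad g = \int B q M_* \D v_* \D \sigma .
\end{equation}
The last expression is orthogonal to $\cN$, which means that $\Div \vu = 0$ and $\Grad (\vr + \vt) = 0$. Together with \eqref{L2}, this gives \eqref{w4} and
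\begin{equation} \label{L8}
v \cdot \Grad g = \mathbb{A} : \Grad \vu + \bm{b} \cdot \Grad \vt .
\end{equation}

\subsection{Compactness in time, acoustic waves}

We claim that
\begin{equation} \label{L9}
g_\ep \to g \quad \mbox{strongly in } L^2(1).
\end{equation}
By Lemma \ref{LL3}, it is enough to consider $P g_\ep$. Let $\Pi_N$ be orthogonal projections of finite rank that converge strongly to the identity of $L^2(\Omega; \cN)$. Lemma \ref{LL2} and the compact embedding of $H^{1/16}(\Omega)$ in $L^2(\Omega)$ imply
\[
\lim_{N \to \infty} \limsup_{\ep \to 0} \| (1 - \Pi_N) P g_\ep \|_{L^2(1)} = 0 .
\]
Thus \eqref{L9} follows once $t \mapsto \int_\Omega \av{\xi g_\ep}$ is shown to be precompact in $L^2(0,T)$ for all $\xi$ in a total subset of the (complexified) space $L^2(\Omega; \cN)$. By the Helmholtz decomposition, such a set is formed by the constant $\xi = 1$, which is covered by \eqref{L2}, and by the functions considered in Steps 1 and 2 below.

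\bigskip

\noindent $\bullet$ {\bf Step 1: Slow modes.}
Let $\xi = \bfphi \cdot v + \psi \zeta$, with $\bfphi$, $\psi$ as in Definition \ref{D2}. Dividing \eqref{P9} by $\ep^2$ we get
\begin{equation} \label{L10}
\left[ \int_\Omega E \av{\xi g_\ep} \right]_{t=0}^{t=\tau} = \int_{\Omega_\tau} \left( \frac{E}{\ep} \av{g_\ep \cT \xi} + \frac{E^2}{\ep^3} \cD_\beta(\xi) \right) + O(\ep^2).
\end{equation}
The integrand on the right is bounded in $L^1(\Omega_T)$ by \eqref{i2}, \eqref{P8}, and \eqref{M1}. Precompactness follows from Helly's theorem.

\bigskip

\noindent $\bullet$ {\bf Step 2: Acoustic modes.}
Let $\varphi \in C^2(\overline{\Omega})$ be a Neumann eigenfunction, $-\Delta_x \varphi = \lambda \varphi$ with $\lambda > 0$. Put
\[
\omega = \pm \sqrt{\frac{5 \lambda}{3}}, \qquad \xi = \varphi \frac{|v|^2}{3} + \frac{5}{3 i \omega} \Grad \varphi \cdot v, \qquad A_\ep(t) = \int_\Omega E \av{\chi_\ep \xi g_\ep}.
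\]
Since $P(|v|^2 v) = 5 v$ and $P(v \otimes v) = \frac13 |v|^2 \mathbb{I}$, we have $P(v \cdot \Grad \xi) = i \omega \xi$. The functions $A_\ep$ are uniformly bounded and absolutely continuous. By \eqref{w3},
\[
\ep A_\ep' = \int_\Omega E \av{g_\ep \, v \cdot \Grad \xi} - \int_{\partial \Omega} E \av{v \cdot \vn \, \xi g_\ep} + \frac{1}{\ep^2} \int_\Omega E^2 \cD_\beta(\xi) + O(\ep).
\]
On the boundary, $\xi$ is even in $v \cdot \vn$ because $\Grad \varphi \cdot \vn = 0$, and so is $d_\ep + \xi_B$. By \eqref{L5}, the boundary integral tends to zero in $L^1(0,T)$. The defect term is $O(\ep)$ in $L^1(0,T)$ by \eqref{P8}. Using Lemma \ref{LL3} in the first term, we conclude
\begin{equation} \label{L11}
\ep A_\ep' - i \omega A_\ep \to 0 \ \mbox{ in } L^1(0,T), \qquad \mbox{in particular } \int_0^T A_\ep \D t \to 0 .
\end{equation}

\bigskip

\noindent $\bullet$ {\bf Step 3: Damping by the wall.}
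We show that $A_\ep \to 0$ in $L^2(0,T)$. Denote by $A_\ep^*$ the complex conjugate, and let $g^\sharp \in L^2(\Omega; \cN)$ be a weak limit of $\int_0^T A_\ep^* g_\ep \D t$. We test \eqref{L3} with $A_\ep^*(t) \Psi(x,v)$, which is legitimate as $A_\ep$ is absolutely continuous. By \eqref{L4}, \eqref{L5}, and \eqref{L11}, the limit reads
\[
\int_{\partial \Omega} \av{v \cdot \vn \, d^\sharp \Psi} = \int_\Omega \av{g^\sharp \, v \cdot \Grad \Psi + (S^\sharp - i \omega g^\sharp) \Psi} .
\]
Here $S^\sharp \in L^2(\Omega \times \R^3; \nu^{-1} M)$ is orthogonal to $\cN$, and $d^\sharp$ is a weak limit of $\int_0^T A_\ep^* d_\ep \D t$ in $L^2(\partial\Omega)$. The boundary datum $\xi_B$ has disappeared by the second relation in \eqref{L11}.

By Lemma \ref{LL1}, the coefficients $\vr^\sharp$, $\vu^\sharp$, $\vt^\sharp$ of $g^\sharp$ belong to $H^1(\Omega)$. Since $d^\sharp$ does not depend on $v$, both $\vu^\sharp$ and $\vt^\sharp$ vanish on $\partial \Omega$. The moments of the equation $i \omega g^\sharp + v \cdot \Grad g^\sharp = S^\sharp$ against $\zeta$, $1$, and $v$ are
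\[
\vr^\sharp = \frac32 \vt^\sharp, \qquad i \omega \vr^\sharp + \Div \vu^\sharp = 0, \qquad i \omega \vu^\sharp + \frac53 \Grad \vr^\sharp = 0 .
\]
Hence $\vr^\sharp$ vanishes on $\partial \Omega$ as well, and the extensions by zero solve the same system in $\R^3$. The Fourier transform of $\vr^\sharp \in L^2(\R^3)$ is then supported on a sphere, so $g^\sharp = 0$. We infer that
\[
\lim_{\ep \to 0} \int_0^T |A_\ep|^2 \D t = \int_\Omega \av{\xi g^\sharp} = 0,
\]
which completes the proof of \eqref{L9}.

\bigskip

Interpolating \eqref{L9} and Lemma \ref{LL3} with \eqref{L1} we get
\begin{equation} \label{L12}
\tg_\ep \to g \ \mbox{ in } L^2(\nu), \qquad g_\ep \to g, \quad \frac{2 k_\ep}{\ep} \to g \ \mbox{ in } L^2(\nu^m) \mbox{ for any } m .
\end{equation}
For the last assertion, note that $k_\ep = z_\ep$ if $G_\ep \leq 2$, and $|k_\ep| \lesssim \ep |g_\ep|$ everywhere. We may also assume convergence almost everywhere. As $(G_\ep - 1)/\ep = \tg_\ep + \frac{\ep}{4} \tg_\ep^2$, the strong convergence claimed in Theorem \ref{T2} follows from \eqref{L1} and \eqref{L12}.

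\subsection{Field equations}

We start with the conservation defects. After division by $\ep^3$, the first and the last term in \eqref{P7} tend to zero in $L^1(\Omega_T)$. The middle one becomes
\[
\aav{q_\ep \, \xi \chi_\ep \, \frac{k_\ep + z_{\ep *} + k_\ep z_{\ep *}}{\ep}}.
\]
The functions $k_\ep$ are bounded and tend to zero a.e. By \eqref{L12} and $B \leq \nu \nu_*$, the factor multiplying $q_\ep$ converges to $\frac12 \xi (g + g_*)$ strongly in the space where $q_\ep$ converges weakly. Since $g + g_*$ is invariant under the collision symmetries,
\begin{equation} \label{L13}
\frac{1}{\ep^3} \cD_\beta(\xi) \to \frac12 \aav{q \, \xi (g + g_*)} = - \frac18 \aav{q (g + g_*) \fd \xi} = 0 \quad \mbox{weakly in } L^1(\Omega_T).
\end{equation}

Next, let $X$ be a component of $\mathbb{A}$ or $\bm{b}$. We have $\av{X z} = - \langle\!\langle \widehat{X} \, \fd z \rangle\!\rangle$, and \eqref{P2} yields
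\[
\frac1\ep \av{X g_\ep} = \av{X \, \frac{\beta(G_\ep) - 2 z_\ep}{\ep^2}} + \frac12 \aav{\widehat{X} (\tg_\ep' \tg_{\ep *}' - \tg_\ep \tg_{\ep *})} - \aav{\widehat{X} q_\ep}.
\]
The fraction in the first term equals $\frac14 \tg_\ep^2$ if $G_\ep \leq 2$, and is always dominated by $C |\tg_\ep| |g_\ep|$. By \eqref{L12}, this term tends to $\frac14 \av{X g^2}$ in $L^1(\Omega_T)$.

The second term is a bounded quadratic form on $L^2(\nu M {\rm d} v)$, so it converges in $L^1(\Omega_T)$ too. As $g' g'_* - g g_* = - \frac12 \fd (g^2)$, its limit is again $\frac14 \av{X g^2}$. The weak limit of the third term is given by \eqref{L7}. Altogether,
\[
\frac1\ep \av{X g_\ep} \to \frac12 \av{X g^2} - \big\langle \widehat{X} \, v \cdot \Grad g \big\rangle \quad \mbox{weakly in } L^1(\Omega_T).
\]
Evaluating the Gaussian integrals, and using \eqref{L8} with the invariance of $\mathcal{L}$ under orthogonal transformations, we obtain
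\begin{equation} \label{L14}
\frac1\ep \av{\mathbb{A} g_\ep} \to \vu \otimes \vu - \frac{|\vu|^2}{3} \mathbb{I} - 2 \mu \Ds \vu, \qquad \frac1\ep \av{\bm{b} g_\ep} \to \frac52 \vt \vu - \kappa \Grad \vt .
\end{equation}
In view of \eqref{i2}, \eqref{L2}, \eqref{L13}, and \eqref{L14}, the limit of \eqref{L10} is \eqref{w5}. Thus $(\vu, \vt)$ is a weak solution of the OB system.

\subsection{Energy inequality}

Suppose finally that \eqref{M2} holds and the data are well prepared. Subtracting \eqref{P9} from \eqref{M2}, we see that $G_\ep$ satisfies the ballistic energy inequality \eqref{P14}. We divide it by $\ep^2$ and examine the terms one by one.

The mass flux through the wall vanishes by \eqref{i5}. Lemma \ref{LP3} and \eqref{M1} therefore bound the boundary term from below by $-C\ep$. At the points where $j_\ep = 0$, the trace and the boundary integrand vanish.

By hypothesis and \eqref{L2} at $t = 0$, and by Fatou's lemma and \eqref{L9} for a.a. $\tau$,
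\[
\frac{\mathcal{E}(0)}{\ep^2} \to \int_\Omega \Big( \frac12 \|g_0\|^2 - \av{\xi_B g_0} \Big), \qquad
\liminf_{\ep \to 0} \frac{\mathcal{E}(\tau)}{\ep^2} \geq \int_\Omega \Big( \frac12 \|g\|^2 - \av{\xi_B g} \Big)(\tau).
\]

The entropy production is handled as in \cite{BGL}. By \eqref{P2},
\[
\liminf_{\ep \to 0} \frac{1}{\ep^4} \int_{\Omega_\tau} E^2 D_\ep \geq \frac14 \int_{\Omega_\tau} \aav{q^2}.
\]
For $X = v \cdot \Grad g$, relation \eqref{L7} and the collision symmetries give
\[
\big\langle \widehat{X} X \big\rangle = - \frac14 \aav{q \, \fd \widehat{X}} \leq \frac12 \aav{q^2}^{1/2} \big\langle \widehat{X} X \big\rangle^{1/2}.
\]
Hence $\frac14 \aav{q^2} \geq \langle \widehat{X} X \rangle = 2 \mu |\Ds \vu|^2 + \kappa |\Grad \vt|^2$.

By \eqref{i2}, \eqref{P15}, \eqref{L13}, and \eqref{L14}, the right--hand side tends to
\[
- \int_{\Omega_\tau} \mathcal{F}(\vu_B, \vt_B) + \int_{\Omega_\tau} (\vr + \vt) \, \vu_B \cdot \Grad \vt_B .
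\]
The last integral is zero, because $\vr + \vt$ does not depend on $x$ and $\vu_B$ is solenoidal and tangent to the wall. This is \eqref{w6}, and the proof of Theorem \ref{T2} is complete. $\Box$

\begin{thebibliography}{99}
\bibitem{AC} L.~Arkeryd and C.~Cercignani. A global existence theorem for the initial-boundary-value problem for the Boltzmann equation when the boundaries are not isothermal. {\em Arch. Rational Mech. Anal.}, 125:271--287, 1993.
\end{thebibliography}

\end{document}
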